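\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\barX}{\overline{X}}
\newcommand{\barK}{\overline{K}}
\newcommand{\barQQ}{\overline{\Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The structure of maximally unipotent and of regular local systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}

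\begin{abstract}
We classify the irreducible complex local systems, of any rank and on any smooth quasi-projective variety, whose monodromy along some boundary divisor is a single Jordan block. Up to a twist, such a local system is either pulled back from a curve or, after an \'etale base change, a symmetric power of a rank two summand of the cohomology of an abelian scheme. We assume neither rigidity, nor integrality, nor the existence of a variation of Hodge structure. In rank two this is a theorem of Corlette--Simpson and Loray--Pereira--Touzet. We deduce Simpson's motivicity conjecture for these local systems. We also prove an analogue for $l$-adic local systems having one de Rham fibre with distinct Hodge--Tate numbers.
\end{abstract}
\maketitle

\section*{Introduction.}

This paper grew out of the examples which end \cite{PT}.

The potential automorphy theorem of Patrikis and Taylor applies to compatible systems with distinct Hodge--Tate numbers. They find such systems among the fibres of Katz's rigid local systems on the punctured line, and they check regularity by a local criterion: the monodromy at one puncture should be a single Jordan block. The criterion makes sense over a base of any dimension, and one might hope for a much larger supply of examples there. We determine all the local systems which satisfy it.

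Let $X$ be a smooth connected quasi-projective variety over $\C$ and let $V$ be a complex local system on $X$ of rank $n\geq 2$. We use the following terms.
\begin{itemize}
\item $V$ is {\em somewhere maximally unipotent} if, on some normal crossings compactification of $X$, its monodromy along some boundary divisor is a single Jordan block. The eigenvalue is arbitrary, and nothing is required at the other divisors.
\item $V$ {\em comes from a curve} if there is a dense open $U\subset X$ and a morphism $f:U\to C$ with connected fibres onto a smooth curve, such that $V|_U$ is the tensor product of a rank one local system and a local system pulled back by $f$.
\item $V$ is {\em of modular type} if there is a dominant \'etale morphism $U\to X$, an abelian scheme $\pi:A\to U$ and a rank two direct summand $W$ of $R^1\pi_*\C$, such that $V|_U$ is the tensor product of a rank one local system and $\Sym^{n-1}W$.
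\end{itemize}

Our main result is the following (see theorem \ref{main}).

\begin{ithm}\label{thma}
An irreducible, somewhere maximally unipotent local system either comes from a curve or is of modular type.
\end{ithm}

Hilbert modular varieties show that the second alternative is needed. Thus a condition on one matrix forces a local system which genuinely depends on more than one parameter to be, up to a twist, of geometric origin.

For $n=2$ the theorem is contained in the classification of Corlette and Simpson \cite{CS}, as completed by Loray, Pereira and Touzet \cite{LPT}, and we use their work. In higher rank the closest results known to us concern projective varieties. Zuo \cite{Zuo} showed that a non-rigid Zariski dense representation into an almost simple group factors through a variety of dimension at most the rank of the group. Langer and Simpson \cite{LS} showed that a variation of Hodge structure of type $(1,1,1)$ with monodromy dense in $\SL_3$ factors projectively through a curve.

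Simpson \cite{Si2} conjectured that rigid local systems are of geometric origin, and Katz \cite{Katz} proved this on the punctured line. Theorem \ref{thma} gives the following case in arbitrary rank and dimension. (See corollary \ref{rigid}.)

\begin{icor}
Suppose that $V$ is irreducible and rigid, with determinant of finite order and quasi-unipotent local monodromy. If $V$ is somewhere maximally unipotent then $V$ is of geometric origin.
\end{icor}

For $l$-adic local systems one can replace the local criterion by regularity itself, imposed on a single fibre. The variety may then be proper. (See theorem \ref{ladic}.)

\begin{ithm}\label{thmc}
Let $K/\Q_l$ be finite, let $X/K$ be a smooth geometrically connected quasi-projective variety, and let $r:\pi_1(X)\to\GL_n(\barQQ_l)$ be continuous and geometrically semi-simple. Suppose that, at one closed point, $r$ is de Rham with $n$ distinct $\tau$-Hodge--Tate numbers for one embedding $\tau$. Let $\fg$ be a simple ideal in the Lie algebra of the geometric monodromy group, regarded as a local system on a finite \'etale cover of $X_{\barK}$. Then either $\fg$ comes from a curve, or $\fg\cong\mathfrak{sl}_2$ and it is of modular type.
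\end{ithm}

These are theorems about the extent of the class of regular families. We prove no new case of automorphy, or of the irreducibility of automorphic Galois representations (for which see \cite{FW}). We also say nothing about which local systems on curves are of geometric origin.

We now describe the proof of theorem \ref{thma}. Mochizuki's theory of harmonic bundles shows that maximal unipotence spreads to a whole connected component $D$ of the ramification divisor, and attaches to $D$ a positive real character $\chi$. If $\chi$ is trivial then $D$ is a fibre of a map to a curve. Here we use Totaro's theorem on disjoint divisors \cite{To}, an idea which we take from \cite{LPT}.

If $\chi$ is non-trivial then, on a surface, $D$ is negative definite, like the resolution of a Hilbert modular cusp. Following Simpson, one would like to deform $V$ to a variation of Hodge structure. In general unipotent monodromy degenerates in such a deformation. The main new point (lemmas \ref{decay} and \ref{clopen}) is that

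\vspace{2mm}
\noindent{\em along a negative definite component of the boundary, being irreducible and maximally unipotent is both an open and a closed condition on a representation.}
\vspace{2mm}

\noindent The variation of Hodge structure which we reach is therefore regular. We show that it is a symmetric power and that it has no projective deformations. So it was projectively isomorphic to $V$ from the start.

Except in theorem \ref{ladic}, a {\em variety} is smooth, connected and quasi-projective over $\C$. A {\em compactification} is smooth and projective with simple normal crossings boundary. A {\em cover} of $X$ is a dominant \'etale morphism $U\to X$ from a variety, not necessarily finite; the image of $\pi_1(U)$ in $\pi_1(X)$ then has finite index. A representation is {\em strongly irreducible} if it has dimension at least $2$ and is irreducible on every subgroup of finite index.

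\section{Generalities on local systems.}

Let $f:X\to C$ be a dominant morphism to a curve with connected general fibre $F$. After shrinking $X$ and $C$, the curve $C$ is affine and $f$ is a topological fibration, so
\[ \pi_1(F)\to\pi_1(X)\to\pi_1(C)\to 1 \]
is exact. Projective representations of the free group $\pi_1(C)$ lift to $\SL_n$. Hence $V$ comes from a curve as soon as $\pi_1(F)$ acts by scalars.

\begin{lem}\label{fibres}
Suppose that $V$ is strongly irreducible, that $U\to X$ is a cover and that $f:U\to C$ is a non-constant morphism to a curve. Suppose that infinitely many fibres of $f$ have a connected component whose fundamental group preserves a line in $V$. Then $V$ comes from a curve.
\end{lem}

\begin{proof}
We may assume that $\C(U)/\C(X)$ is Galois, with group $A$. We may also assume that $k=\C(C)$ is algebraically closed in $\C(U)$, and that $f$ is a fibration with connected fibre $F$.

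The image of $\pi_1(F)$ is normal in that of $\pi_1(U)$ and preserves a line. So it acts by a sum of characters, and $\pi_1(U)$ permutes the isotypic components. By strong irreducibility there is only one component. Thus $\pi_1(F)$ acts by scalars, and the projective representation of $\pi_1(U)$ factors through $\pi_1(C)$.

For $a\in A$ the general fibre $F'$ of the rational map $f\circ a$ also has scalar monodromy. If $f$ were non-constant on $F'$, then $\pi_1(F')$ would have image of finite index in $\pi_1(C)$. The projective monodromy of $V$ would then be finite, which is impossible. Hence $A$ preserves $k$.

The field $k^A=k\cap\C(X)$ defines a rational map from $X$ to a curve with connected general fibre $F_0$. Since $F_0$ is dominated by a fibre of $f$, the projective image of $\pi_1(F_0)$ is finite. It is normal in the projective image of $\pi_1(X)$. So a subgroup of finite index in $\pi_1(X)$ commutes with the action of $\pi_1(F_0)$ up to $n^{th}$ roots of unity, and a smaller subgroup of finite index commutes with it exactly. By Schur's lemma $\pi_1(F_0)$ acts by scalars.
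\end{proof}

We will use theorem 2.1 of \cite{To}. It concerns three pairwise disjoint, connected, non-zero effective divisors on a smooth projective variety, with proportional classes in rational cohomology. It asserts that they are rational multiples of fibres of a morphism to a curve.

\begin{lem}\label{three}
Suppose that $V$ is strongly irreducible. Let $Z$ be a non-zero connected effective divisor on a compactification $\barX$ such that $Z\cdot C=0$ for every curve $C$ in the support of $Z$. Suppose that this support has a connected open neighbourhood $T$ such that $\pi_1(T\cap X)$ preserves a line $\C w$ in $V$. Then $V$ comes from a curve.
\end{lem}

\begin{proof}
Choose $\gamma_1,\gamma_2,\gamma_3\in\pi_1(X)$ such that the lines $\C\gamma_iw$ are distinct. The representation and the vector $w$ are defined over a finitely generated subring of $\C$. Reduce modulo a maximal ideal at which the $\gamma_iw$ remain pairwise linearly independent. This gives a finite quotient of $\pi_1(X)$ in which the image of $\pi_1(T\cap X)$ has index at least $3$.

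Let $X'\to X$ be the corresponding Galois cover and let $\barX'$ be the normalization of $\barX$ in $X'$. The preimage of $T\cap X$ has at least three connected components. As $\barX'$ is normal, so does the preimage of $T$, and each of them surjects onto $T$. Hence, on a resolution $Y$ of $\barX'$, the pull-back of $Z$ has at least three connected components $Z_1,Z_2,Z_3$.

Each $Z_i$ has degree zero on every curve contained in any $Z_j$. By the Hodge index theorem their classes are proportional on a general complete intersection surface in $Y$, and so on $Y$ by the Lefschetz theorem. Totaro's theorem gives a morphism from $Y$ to a curve with a fibre supported on $Z_1$. The nearby fibres map into $T$, so lemma \ref{fibres} applies.
\end{proof}

Next we recall the rank two case. Let $W$ be a local system with monodromy Zariski dense in $\SL_2$, and suppose that $W$ does not come from a curve. By theorem A of \cite{LPT} its local monodromy is quasi-unipotent. By the main theorem of \cite{CS} it is then pulled back from a tautological local system on a polydisc Shimura stack. In particular, on a finite cover, it is a summand of $R^1\pi_*\C$ for an abelian scheme $\pi$.

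\begin{lem}\label{ranktwo}
Suppose that $V$ is strongly irreducible and does not come from a curve. Suppose that its projective monodromy lies in the image of $\Sym^{n-1}:\PGL_2\to\PGL_n$. Then $V$ is of modular type. We may take the rank two local system $W$ to have trivial determinant and unipotent local monodromy, and it does not come from a curve.
\end{lem}

\begin{proof}
The obstruction to lifting from $\PGL_2$ to $\SL_2$ is a class in $H^2(X,\mu_2)$, and so vanishes on a cover. A lift $W$ has dense monodromy by strong irreducibility. By lemma \ref{fibres} it does not come from a curve on any cover. Apply the results just recalled, and pass to a further finite cover to make the local monodromy unipotent.
\end{proof}

Let $G$ be a simple adjoint group with Lie algebra $\fg$ and Borel subgroup $B$. Let $(\cE,\nabla)$ be an algebraic flat $G$-bundle on $X$ with an algebraic reduction to $B$. The second fundamental form $\theta$ of the reduction is a $1$-form valued in the bundle associated to $\fg/\mathfrak{b}$. We call the reduction {\em transversal} if $\theta=\sum_\alpha\theta_\alpha$, where $\alpha$ runs over the simple roots and $\theta_\alpha$ is valued in the line bundle associated to $\fg_{-\alpha}$.

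If $X$ is a curve and no $\theta_\alpha$ vanishes anywhere, this is an oper. We recall the Drinfeld--Sokolov normal form (section 4.2.4 of \cite{Fr}). Fix a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e,h\in\mathfrak{b}$. Fix a homogeneous basis $p_1=e,p_2,\dots,p_m$ of the centralizer of $e$, of degrees $1=d_1<d_2\leq\dots\leq d_m$. Given an oper on a disc with coordinate $z$, there is a unique trivialization of the $B$-bundle in which
\[ \nabla=d+\Big(f+\sum_i v_i(z)p_i\Big)dz. \]
It is obtained from any other trivialization by algebraic operations and differentiation. Under a change of coordinate it changes by a map to the principal $\PGL_2$, and the differentials $v_i(dz)^{d_i+1}$ for $i\geq2$ are unchanged.

\begin{lem}\label{oper}
Suppose that $G$ has rank at least $2$, that the reduction is transversal and that no $\theta_\alpha$ is identically zero. Then at least one of the following holds.
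\begin{enumerate}
\item The monodromy of $\nabla$ lies in a principal $\PGL_2$.
\item On some cover the adjoint bundle has a non-zero horizontal section.
\item On some cover there is a non-constant regular function $v$ such that $\theta$ vanishes on the general fibres of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\alpha$ and $\beta$ are adjacent simple roots, the vanishing of the $\fg_{-\alpha-\beta}$-component of the curvature says that $\theta_\alpha\wedge\theta_\beta=0$. The Dynkin diagram is connected. So, after shrinking $X$, all the $\theta_\alpha$ are nowhere vanishing multiples of one nowhere vanishing algebraic $1$-form $\omega$. The local developing maps to $G/B$ then have constant rank one. Hence, locally in the analytic topology, all our data are pulled back from an oper on a disc by a submersion $z$, and $dz$ is a multiple of $\omega$.

For $i\geq 2$ the symmetric differentials $w_i=v_i(dz)^{d_i+1}$ are globally defined. If they all vanish, the normal forms glue to a flat reduction to the principal $\PGL_2$, and (1) holds.

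The $w_i$ are algebraic. To see this, shrink $X$ and choose \'etale coordinates $x_1,x_2,\dots$ with $\omega(\partial_1)$ invertible. Along each curve on which only $x_1$ varies we have an oper with coordinate $x_1$. The coefficients $u_i$ of these opers are algebraic functions on $X$, and $w_i=u_i\,(\omega/\omega(\partial_1))^{d_i+1}$.

Suppose that $w_i\neq0$. On a cover we can write $w_i=\eta^{d_i+1}$ with $\eta$ a nowhere vanishing algebraic $1$-form. Locally $\eta$ is pulled back from the disc, so we may choose $z$ with $dz=\eta$. This determines $z$ up to translation. We therefore get a global normal form
\[ \nabla=d+\Big(f+\sum_j v_jp_j\Big)\eta. \]
It is algebraic, because it can be computed with the derivation $\partial_1/\eta(\partial_1)$. If all the $v_j$ are constant, then $f+\sum v_jp_j$ is horizontal and (2) holds. Otherwise some $v_j$ is non-constant. It is locally a function of $z$, so (3) holds.
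\end{proof}

The last lemma of this section will show that a symmetric power has no projective deformations.

\begin{lem}\label{vanish}
Let $X$ be a surface. Let $W$ be a strongly irreducible rank two local system with trivial determinant and unipotent local monodromy. Suppose that $W$ underlies a polarizable real variation of Hodge structure of type $\{(1,0),(0,1)\}$, and that it does not come from a curve. Then $H^1(X,\Sym^mW)=0$ for all $m\geq2$.
\end{lem}

\begin{proof}
Let $\barX$ be a compactification with boundary $B$. Let $B_\infty$ be the union of the components of $B$ with non-trivial monodromy. The variation extends to $\barX-B_\infty$, and its period map to the upper half plane tends to the boundary of the half plane at each point of $B_\infty$. Let $L$ be the canonical extension of the Hodge line bundle. Write $R$ for the divisorial part of the zero scheme of the Kodaira--Spencer map
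\[ \theta:L^{2}\longrightarrow\Omega^1_{\barX}(\log B). \]
Then the saturation of the image of $\theta$ is $L^2(R)$.

We use the following standard consequences of \cite{Sch}. Along a component $C$ of $B_\infty$ the residue of $\theta$ trivializes $L^2|_C$, so $L\cdot C=0$ and $C\not\subset R$. For any other curve $C$ we have $L\cdot C\geq0$, with equality exactly when the period map is constant on $C$; in that case $C$ is disjoint from $B_\infty$. Thus $L$ is nef and not numerically trivial, and it has degree zero on each component of $R$. Moreover $L\cdot L=0$, because a logarithmic connection with nilpotent residues has vanishing rational Chern classes (appendix B of \cite{EV}).

Call a curve $C$ {\em null} if $L\cdot C=0$. We claim that every finite set of null curves has negative definite intersection matrix. It is negative semi-definite by the Hodge index theorem. If it is not definite, take a non-zero integral vector of square zero, replace its coefficients by their absolute values, and take a connected component. This gives a connected effective divisor $Z$, made of null curves, which is orthogonal to each of its components.

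Either $Z$ lies in $B_\infty$ or it is disjoint from $B_\infty$. In the first case the monodromy of a neighbourhood of $Z$ preserves the line fixed by the local monodromies, since commuting non-trivial unipotent elements of $\SL_2$ fix the same line. In the second case it preserves the Hodge line, which is constant along $Z$. Either way lemma \ref{three} shows that $W$ comes from a curve. This proves the claim.

Now $H^1(X,\Sym^mW)$ carries a real mixed Hodge structure of weights at least $m+1\geq3$. By \cite{Sa}, its $p^{th}$ Hodge graded piece is the first hypercohomology group of
\[ E^p\longrightarrow E^{p-1}\otimes\Omega^1_{\barX}(\log B)\longrightarrow E^{p-2}\otimes\Omega^2_{\barX}(\log B). \]
Here $E^p=L^{2p-m}$ for $0\leq p\leq m$ and $E^p=0$ otherwise, and the maps are given by non-zero multiples of $\theta$. A real mixed Hodge structure with $F^2=0$ has weights at most $2$. So it suffices to show that this group vanishes for $2\leq p\leq m+1$.

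In this range the first map is injective and the kernel of the second is $E^{p-1}\otimes L^2(R)$. The group is therefore $H^0(R,E^p(R)|_R)$ if $p\leq m$, and $H^0(\barX,L^{m+2}(R))$ if $p=m+1$.

Any non-zero effective divisor $R'\leq R$ has a component $C$ with $R'\cdot C<0$, by the claim. The exact sequence
\[ 0\to\cO_{R'-C}(R'-C)\to\cO_{R'}(R')\to\cO_C(R')\to0 \]
and induction on $R'$ then show that $H^0(R,E^p(R)|_R)=0$.

Finally suppose that $Z$ is the divisor of a non-zero section of $L^{m+2}(R)$. Then $Z\cdot L=0$, so the components of $Z$ are null. As $(Z-R)^2=(m+2)^2L\cdot L=0$, the claim gives $Z=R$. This makes $L$ numerically trivial, a contradiction.
\end{proof}

\section{Maximally unipotent boundary divisors.}

We need three results about harmonic bundles.

\begin{enumerate}
\item[(H1)] A semi-simple local system on $X$ has a tame pluriharmonic metric whose Higgs field has purely imaginary residual eigenvalues (\cite{JZ}, and part 5 of \cite{Mo2}). For a non-zero local flat section $v$, the function $\log|v|^2$ is plurisubharmonic. Suppose that the monodromy on a punctured disc transverse to the boundary is $\exp N$ with $N$ nilpotent, and that $Nv=0$. Then on this disc
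\[ \log|v|^2=-k\log(-\log|z|)+O(1), \]
where $k\geq 0$ is maximal such that $v\in\operatorname{Im}N^k$ (section 7 of \cite{Si1}).
\item[(H2)] Suppose that two boundary divisors cross, and that a semi-simple local system has unipotent monodromies $\exp N_1$ and $\exp N_2$ along them. Then its space of multivalued flat sections near a general point of the crossing is a fibre of a mixed twistor structure, on which $N_1$ and $N_2$ are morphisms of weight $-2$. For all $a_1,a_2>0$ the weight filtration is that of $a_1N_1+a_2N_2$. Together with one fixed pairing, each such operator polarizes the primitive parts (theorem 12.22 of \cite{Mo2}).
\item[(H3)] Every connected component of $\Hom(\pi_1(X),\GL_n(\C))$ contains the monodromy of a polarizable complex variation of Hodge structure (chapter 10 of \cite{Mo1}).
\end{enumerate}

We call a nilpotent or unipotent matrix {\em regular} if it has one Jordan block.

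\begin{lem}\label{cross}
In the situation of {\rm (H2)} suppose that $N_1$ is regular. Then either $N_2=0$, or $N_2\equiv cN_1$ modulo $N_1^2\C[N_1]$ with $c\in\R_{>0}$.
\end{lem}

\begin{proof}
As $N_2$ is nilpotent and commutes with $N_1$, the congruence holds for some $c\in\C$. For general $a_1,a_2>0$ the operator $N=a_1N_1+a_2N_2$ is regular. So the weight filtration is the full flag of kernels of powers of $N_1$. The form defined by $N^{n-1}$ on the top graded piece is a polarization for all $a_1,a_2>0$. Hence $(a_1+ca_2)^{n-1}$ is non-zero and has constant argument, which forces $c\in\R_{\geq0}$.

If $c=0$ then $N_2$ is a morphism of mixed twistor structures which vanishes on the associated graded. Such morphisms are strict \cite{Si3}, so $N_2=0$.
\end{proof}

Fix a compactification $\barX$ and a connected component $D$ of its boundary, with irreducible components $D_j$. Choose tubular neighbourhoods $T_j$ of the $D_j$ which meet no other part of the boundary. Choose them so that the connected components of $T_i\cap T_j$ correspond to those of $D_i\cap D_j$. Put $T=\bigcup T_j$, $T^*=T-D$ and $T_j^*=T_j-D$. By an {\em edge} $e:j\to i$ we mean an ordered pair $j\neq i$ together with a connected component of $D_j\cap D_i$. We write $\bar e$ for the opposite edge.

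Let
\[ \cU\subset\Hom(\pi_1(X),\GL_n(\C)) \]
be the set of irreducible representations whose monodromy along every $D_j$ is regular unipotent. A semi-simple representation whose image contains a single Jordan block is strongly irreducible. Indeed it stays semi-simple on a subgroup of finite index, and positive powers of the block are indecomposable.

Let $\rho\in\cU$. The meridian of $D_j$ is central in $\pi_1(T_j^*)$, so its logarithm $N_j$ is a flat endomorphism over $T_j^*$. For each edge $e:j\to i$, lemma \ref{cross} gives $c_e>0$ such that $N_i\equiv c_eN_j$ modulo $N_j^2\C[N_j]$ on the corresponding overlap. Clearly $c_ec_{\bar e}=1$.

The flags $\{\ker N_j^k\}$ glue to a flat flag on $T^*$, with graded pieces $\gr_1,\dots,\gr_n$. Over $T_j^*$ the operator $N_j$ trivializes each $\Hom(\gr_{k+1},\gr_k)$. So all these rank one local systems are isomorphic to the one obtained by gluing trivial local systems on the $T_j$ by the constants $c_e$. We denote it, and its $\R_{>0}$-valued character, by $\chi_c$. It is trivial exactly when there are $a_j>0$ with $a_i=c_ea_j$ for all $e:j\to i$. If $\psi$ is the character of $\pi_1(T^*)$ on the line $\gr_1$, then
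\begin{equation}\label{psi}
|\psi|^2=|\det\rho|^{2/n}\chi_c^{\,n-1}.
\end{equation}

\begin{lem}\label{trivial}
If $\rho\in\cU$ and $\chi_c$ is trivial, then $\rho$ comes from a curve.
\end{lem}

\begin{proof}
The second step of the flag, tensored with $\gr_1^{-1}$, is an extension of the trivial local system by itself. Its class in $H^1(T^*,\C)$, suitably scaled, takes the value $a_j>0$ on the meridian of $D_j$. By the residue exact sequence $\sum a_j[D_j]=0$ in $H^2(T,\C)$.

The classes $[D_j]$ are rational, so such a relation also holds with positive integer coefficients. This gives an effective divisor with support $D$ which has degree zero on every curve in $D$. Now apply lemma \ref{three}.
\end{proof}

In the next four lemmas $X$ is a surface. In $H_1(T_j^*,\mathbb{Z})$ the meridian $u_j$ of $D_j$ and the meridians $u_e$ of the branches crossing $D_j$ satisfy Mumford's relation \cite{Mu}
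\begin{equation}\label{mumford}
(D_j^2)\,u_j+\sum_{e:j\to i}u_e=0 .
\end{equation}
Here and below the sum is over all edges starting at $j$. We call a family $c=(c_e)$ of positive reals {\em balanced} if $c_ec_{\bar e}=1$ for all $e$, and $\sum_{e:j\to i}c_e=-D_j^2$ for all $j$. Balanced families form a compact set.

\begin{lem}\label{definite}
The family $c$ attached to $\rho\in\cU$ is balanced. If $\chi_c$ is non-trivial then $D$ is negative definite.
\end{lem}

\begin{proof}
The group $\rho(\pi_1(T_j^*))$ centralizes a regular unipotent element, and so is abelian. Applying $\rho$ to (\ref{mumford}) and taking logarithms shows that $c$ is balanced. It follows that for real $x_j$ we have
\[ \Big(\sum_j x_jD_j\Big)^2=-\frac12\sum_j\sum_{e:j\to i}c_e^{-1}(x_i-c_ex_j)^2 . \]
If this vanishes for some $x\neq0$ then $\chi_c$ is trivial.
\end{proof}

\begin{lem}\label{nocurve}
If $D$ is negative definite then no $\rho\in\cU$ comes from a curve.
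\end{lem}

\begin{proof}
Suppose that $\rho$ does. After blowing up $\barX$ we get a morphism $f$ to a complete curve, with connected fibres, through which $\rho$ projectively factors. The total transform $D'$ of $D$ is negative definite.

The strict transform of $D_j$ has projective monodromy of infinite order. So it lies over a point of the curve at which the projective monodromy has infinite order. Every component of the fibre over that point then has non-trivial monodromy, and so lies over the boundary of $\barX$. The fibre is connected, so it is contained in $D'$. But a fibre has square zero.
\end{proof}

The next lemma is the key to the argument. It converts the monodromy of a plurisubharmonic function around the cycles of $D$ into decay along $D$. Let $s_j$ be the canonical section of $\cO(D_j)$, and put $t_j=-\log\|s_j\|^2$ for some smooth metric.

\begin{lem}\label{decay}
Suppose that $D$ is negative definite, that $c$ is balanced and that $\kappa>0$. For each $j$ let $\varphi_j$ be a continuous plurisubharmonic function on $T_j^*$, bounded above near each point of $D\cap T_j$. Suppose that
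\[ \varphi_i=\varphi_j+\kappa\log c_e \]
on the overlap corresponding to each edge $e:j\to i$. Then for every $\kappa'\in(0,\kappa)$ we have $\varphi_j\leq-\kappa'\log t_j+O(1)$ near $D_j$.
\end{lem}

\begin{proof}
For real $\sigma$ define a matrix $M(\sigma)$ by
\[ (M(\sigma)b)_j=(D_j^2)\,b_j+\sum_{e:j\to i}c_e^\sigma b_i . \]
As $D$ is connected, the Perron--Frobenius theorem shows that $M(\sigma)$ has a unique eigenvalue $\lambda(\sigma)$ with a positive eigenvector. We have $\lambda(0)<0$ because $D$ is negative definite, and $\lambda(1)=0$ because $c$ is balanced. The spectral radius of a non-negative matrix with log-convex entries is log-convex \cite{Ki}. Applying this to $M(\sigma)$ plus a large scalar, we find that $\lambda(\sigma)>0$ for $\sigma>1$.

Take $\sigma=\kappa/\kappa'$. We can then choose $b_j>0$ and $\eta\in(0,1)$ such that, for all $j$,
\begin{equation}\label{ample}
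(D_j^2)\,b_j+(1-\eta)\sum_{e:j\to i}c_e^\sigma b_i>0 .
\end{equation}
For $e:j\to i$ let $D_e$ be the corresponding branch of $D_i$ in $T_j$, and define $t_e$ on $T_j$ from $D_e$ as $t_j$ was defined from $D_j$. On $T_j^*$ put
\[ y_j=b_jt_j+(1-\eta)\sum_{e:j\to i}c_e^\sigma b_it_e+h_j , \]
where $h_j$ is a smooth function on $T_j$. The form $dd^cy_j$ extends smoothly to $T_j$, and by (\ref{ample}) its integral over $D_j$ is positive. So we can choose $h_j$ to make its restriction to $D_j$ positive. After adding to $h_j$ a large multiple of $\|s_j\|^2$, the function $y_j$ is strictly plurisubharmonic on $K_j-D$ for some compact neighbourhood $K_j\subset T_j$ of $D_j$.

Let $\Omega$ be a small open neighbourhood of $D$, whose closure is covered by the interiors of the $K_j$. If $\Omega$ is small enough then $y_j>0$ on $(K_j\cap\overline\Omega)-D$, and there we put
\[ f_j=\varphi_j+\kappa'\log y_j . \]
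On the overlap for $e:j\to i$ we have $f_i=\varphi_j+\kappa'\log(c_e^\sigma y_i)$.

A point of $(\partial K_j\cap\overline\Omega)-D$ is close to some branch $D_e$ and is bounded away from $D_j$. At such a point
\[ y_j=(1-\eta)c_e^\sigma b_it_i+O(1),\qquad c_e^\sigma y_i=c_e^\sigma b_it_i+O(1). \]
So if $\Omega$ is small enough the point lies in $K_i$ and $f_j<f_i$ there. Define an upper semi-continuous function on $\overline\Omega-D$ by
\[ f(P)=\max\{f_j(P):P\in K_j\}. \]
We have just shown that any $j$ attaining this maximum has $P$ in the interior of $K_j$.

By Grauert's theorem \cite{Gr}, $D$ can be contracted to a point. So we may assume that there are holomorphic functions $g_1,\dots,g_r$ near $\overline\Omega$ whose common zero set is $D$. The function $g=\log\sum|g_k|^2$ is plurisubharmonic. If $\delta$ denotes the distance to $D$, then $g\leq2\log\delta+O(1)$, while $f\leq\kappa'\log(-\log\delta)+O(1)$. Hence, for $0<\epsilon\leq1$, the function $f+\epsilon g$ tends to $-\infty$ along $D$, and it attains its maximum at some $P\in\overline\Omega-D$.

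Suppose that $P\in\Omega$. Then $P$ is a local maximum of
\[ (\varphi_j+\epsilon g)+\kappa'\log y_j \]
for some $j$. Restrict this function to a small holomorphic disc through $P$ whose tangent line at $P$ is killed by $\partial y_j$. The first term is subharmonic. The second has positive Laplacian at $P$, and so near $P$, because
\[ dd^c\log y_j=y_j^{-1}dd^cy_j-y_j^{-2}\,dy_j\wedge d^cy_j . \]
Such a sum has no local maximum. Therefore $P\in\partial\Omega$.

Thus $f+\epsilon g$ is bounded above independently of $\epsilon$. Letting $\epsilon$ tend to $0$, we see that $f$ is bounded above. Since $y_j\geq b_jt_j-O(1)$, the lemma follows.
\end{proof}

\begin{lem}\label{clopen}
If $D$ is negative definite then $\cU$ is open and closed in the representation space $\Hom(\pi_1(X),\GL_n(\C))$.
\end{lem}

\begin{proof}
First let $\tau$ be close to a point of $\cU$. Then $\tau$ is irreducible, each $\tau(u_j)$ has a cyclic vector, and the eigenvalues of $\tau(u_j)$ are close to $1$. The centralizer of $\tau(u_j)$ is commutative, so $\tau(\pi_1(T_j^*))$ is abelian and can be made triangular.

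Let $r_j$ be the maximum of $|\log\mu|$ over the eigenvalues $\mu$ of $\tau(u_j)$. Applying a suitable diagonal entry to (\ref{mumford}) and taking logarithms gives
\[ -(D_j^2)\,r_j\leq\sum_{e:j\to i}r_i . \]
Hence $(\sum r_jD_j)^2\geq0$, and all the $r_j$ vanish. So each $\tau(u_j)$ is unipotent with a cyclic vector, and $\tau\in\cU$.

Now let $\tau$ be the limit of a sequence in $\cU$. The $\tau(u_j)$ are unipotent. After passing to a subsequence, the balanced families converge to a balanced family $c$, and the lines $\gr_1$ converge to a line stable under $\tau(\pi_1(T^*))$. The character $\psi$ of this line satisfies (\ref{psi}), with $\tau$ in place of $\rho$. The semi-simplification $\tau^{\mathrm{ss}}$ also contains a line on which $\pi_1(T^*)$ acts by $\psi$.

Twist $\tau^{\mathrm{ss}}$ by $|\det\tau|^{-1/n}$. This does not alter the monodromy along $D$, and now $|\psi|^2=\chi_c^{\,n-1}$. Give the twist a metric as in (H1). On each $T_j^*$ choose a non-zero multivalued flat section $v_j$ of our line. As $|\psi|$ is trivial on $\pi_1(T_j^*)$, the function $\varphi_j=\log|v_j|^2$ is single valued and plurisubharmonic. As $|\psi|^2=\chi_c^{\,n-1}$, we may scale the $v_j$ so that
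\[ \varphi_i=\varphi_j+(n-1)\log c_e \]
on the overlaps.

By (H1), $\varphi_j$ is bounded above on each small punctured disc transverse to $D$ at a smooth point. So it is bounded by its maximum on the boundary circle. This shows that $\varphi_j$ is locally bounded above at smooth points of $D$. Applied in each variable in turn, it shows the same at the crossings.

Lemma \ref{decay} now gives $\varphi_j\leq-\kappa'\log t_j+O(1)$ for every $\kappa'<n-1$. Comparing with (H1), we see that $v_j$ lies in the image of the $(n-1)^{st}$ power of the logarithm of $\tau^{\mathrm{ss}}(u_j)$. So $\tau^{\mathrm{ss}}(u_j)$ is regular for every $j$. It follows that $\tau^{\mathrm{ss}}$ is irreducible, whence $\tau\cong\tau^{\mathrm{ss}}$ and $\tau\in\cU$.
\end{proof}

\begin{thm}\label{main}
An irreducible, somewhere maximally unipotent local system $V$ on a variety $X$ comes from a curve or is of modular type.
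\end{thm}

\begin{proof}
We may assume that $\dim X\geq2$. As noted above, $V$ is strongly irreducible. By lemma \ref{fibres} we may twist $V$ and pass to finite covers. On a finite cover $\det V$ has an $n^{th}$ root, so we may assume that the monodromy $\rho$ is valued in $\SL_n$. A finitely generated linear group has a neat subgroup of finite index. So we may also assume that no element of the image has a non-trivial root of unity as an eigenvalue. Then some boundary divisor has regular unipotent monodromy.

Enlarge $X$ so that every boundary divisor has non-trivial monodromy. A matrix which commutes with a regular unipotent matrix has only one eigenvalue. Hence a boundary divisor which crosses one with regular unipotent monodromy has unipotent monodromy, and this is regular by lemma \ref{cross}. So $\rho\in\cU$ for some connected component $D$ of the boundary. If $\chi_c$ is trivial we are done by lemma \ref{trivial}.

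Suppose that $\chi_c$ is non-trivial. By lemma \ref{ranktwo} it suffices to show that the projective image of $\rho$ lies in a conjugate of $\Sym^{n-1}\PGL_2$. We may assume that $n\geq3$.

Replace $\barX$ by a general complete intersection surface. This does not change the image of $\rho$. The $D_j$ remain irreducible and every component of every $D_i\cap D_j$ meets the surface. So $D$ remains connected and $\chi_c$ remains non-trivial. By lemma \ref{definite}, $D$ is negative definite.

By (H3) the connected component of $\rho$ contains the monodromy $\rho_0$ of a polarizable complex variation of Hodge structure. By lemma \ref{clopen} we have $\rho_0\in\cU$, and by lemma \ref{nocurve} it does not come from a curve.

The limit mixed Hodge structure along $D_j$ has one dimensional graded pieces, which $N_j$ links by maps of type $(-1,-1)$. So the Hodge numbers of $\rho_0$ are $(1,\dots,1)$, as in lemma 2.8 of \cite{PT}. The Hodge filtration is algebraic, by the nilpotent orbit theorem for complex variations \cite{De}. It therefore gives a transversal reduction of the associated $\PGL_n$-bundle to a Borel subgroup. No $\theta_\alpha$ vanishes identically, because $\rho_0$ is irreducible.

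Apply lemma \ref{oper}. Its second alternative contradicts strong irreducibility. In its third alternative the Hodge flag is flat along the general fibres of $v$, so $\rho_0$ would come from a curve by lemma \ref{fibres}. Hence the projective image of $\rho_0$ lies in a conjugate of $\Sym^{n-1}\PGL_2$.

By lemma \ref{ranktwo} there is a cover $U$ on which $\rho_0$ is a twist of $\Sym^{n-1}W$, with $W$ as described there. As a summand of a weight one variation, $W$ underlies a polarizable complex variation of weight one. It is not unitary. So its monodromy lies in $SU(1,1)\cong\SL_2(\R)$, and lemma \ref{vanish} applies to it. Restriction to $U$ is injective on $H^1$, so
\[ H^1(X,\operatorname{ad}^0\rho_0)\hookrightarrow\bigoplus_{k=1}^{n-1}H^1(U,\Sym^{2k}W)=0 . \]

Thus the conjugacy class of the projectivization of $\rho_0$ is open in the space $\Hom(\pi_1(X),\PGL_n(\C))$. It is also closed, as $\rho_0$ is irreducible. Since $\rho$ and $\rho_0$ lie in one connected component, they are projectively conjugate. The theorem follows.
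\end{proof}

\section{Applications}

We first consider rigid local systems. An irreducible local system is {\em rigid} if it has no non-trivial deformation which fixes its determinant and the conjugacy classes of its local monodromies. It is {\em of geometric origin} if its restriction to a dense open subset is a direct summand of the cohomology of a smooth projective family. By pushing forward, the second property can be checked on a cover.

\begin{cor}\label{rigid}
Suppose that $V$ is irreducible, rigid and somewhere maximally unipotent, with determinant of finite order and quasi-unipotent local monodromy. Then $V$ is of geometric origin. More precisely, either $V$ is of modular type, or on a dense open subset it is a finite order twist of the pull-back of one of Katz's rigid local systems on the punctured line.
\end{cor}

\begin{proof}
If $V$ does not come from a curve, it is of modular type by theorem \ref{main}. By lemma \ref{ranktwo} it is then, on a cover, a twist of $\Sym^{n-1}W$ with $\det W$ trivial. The twist has finite order, and the corollary follows in this case.

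Otherwise write $V|_U=f^*V_C\otimes\xi$, where $C$ is affine and $\det V_C$ is trivial. Then $\xi$ has finite order. Restricting to a curve in $U$ which dominates $C$ shows that $V_C$ has quasi-unipotent local monodromy. At least one of its local monodromies is not scalar.

Let $\overline C$ be the smooth completion of $C$. A prime divisor of $\barX$ either dominates $\overline C$ or maps to a point. Accordingly the monodromy of $f^*V_C$ along it is trivial or a power of a local monodromy of $V_C$. Consider a deformation of $V_C$ which fixes the determinant and the local conjugacy classes. It gives a deformation of $V|_U$ which fixes the conjugacy class along every divisor, and which therefore extends to $X$. As $\pi_1(U)\to\pi_1(C)$ is surjective, we conclude that $V_C$ is rigid.

The deformation space of $V_C$ is smooth of dimension
\[ (2g-2)(n^2-1)+\sum_s\dim\mathcal{C}_s , \]
where $g$ is the genus of $\overline C$ and the $\mathcal{C}_s$ are the local conjugacy classes. This number is zero, so $g=0$ and $V_C$ is cohomologically rigid. By theorem 8.4.1 of \cite{Katz} it is of geometric origin. Hence so is $V$.
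\end{proof}

We finish with theorem \ref{thmc}. Let $K/\Q_l$ be finite. We fix isomorphisms $\barK\cong\C$ and $\barQQ_l\cong\C$. An $l$-adic local system on a variety over $\barK$ then gives a complex local system, and our definitions apply to it. We use the following results.

\begin{enumerate}
\item[(P1)] An $l$-adic local system on a smooth connected variety over $K$ which is de Rham at one closed point is de Rham \cite{LZ}.
\item[(P2)] There is an exact tensor functor, compatible with pull-back, from de Rham local systems to algebraic bundles with a regular flat connection and a filtration satisfying Griffiths transversality. At closed points it is $D_{\mathrm{dR}}$. The space of horizontal sections has the same dimension as the space of geometric invariants (theorem 1.1 of \cite{DLLZ}).
\item[(P3)] For local systems with unipotent local monodromy this extends to a tensor functor to filtered logarithmic connections on a compactification, with locally free graded pieces. The space of global sections of the graded bundle which are killed by the Kodaira--Spencer map again has the same dimension as the space of geometric invariants (theorems 3.2.7 and 3.2.12 of \cite{DLLZ}).
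\end{enumerate}

If the coefficient field is a finite extension of $\Q_l$, we enlarge $K$ to contain its conjugates. These statements then hold for the summand belonging to each embedding of the coefficients.

\begin{thm}\label{ladic}
Let $X/K$ be smooth, geometrically connected and quasi-projective, and let $r:\pi_1(X)\to\GL_n(\barQQ_l)$ be continuous and geometrically semi-simple. Suppose that there is a closed point $x$ and an embedding $\tau:K(x)\hookrightarrow\barQQ_l$ such that $r|_{G_{K(x)}}$ is de Rham with $n$ distinct $\tau$-Hodge--Tate numbers. Let $\fg$ be a simple ideal in the Lie algebra of the geometric monodromy group. Then, on a finite cover of $X_{\barK}$, the local system $\fg$ comes from a curve, or $\fg\cong\mathfrak{sl}_2$ and it is of modular type.
\end{thm}

\begin{proof}
Let $G$ be the adjoint group of $\fg$. After a finite \'etale cover and an extension of $K$, the group $\pi_1(X)$ preserves $\fg$ and acts on it through $G(\barQQ_l)$. We may also assume that the image lies in a small congruence subgroup. By Grothendieck's monodromy theorem the local monodromy is then unipotent on every smooth variety mapping to $X$.

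The geometric image is Zariski dense in $G$, so $\fg$ is strongly irreducible. If $G=\PGL_2$ the theorem follows from lemma \ref{ranktwo}. Suppose that $G$ has rank at least $2$.

As $\fg\subset r\otimes r^\vee$, it is de Rham by (P1). The summand of (P2) determined by $\tau$ gives a filtered flat $G$-bundle. The Hodge--Tate cocharacter of $r$ at $x$ has distinct weights, so its centralizer in $\fg$ is abelian. Thus the filtration is given by a regular cocharacter of $G$, and it defines a reduction to a Borel subgroup. A regular dominant cocharacter can take the value $1$ only on simple roots. So Griffiths transversality shows that the reduction is transversal.

We claim that, if $Y\to X$ is a morphism from a smooth variety on which some $\theta_\alpha$ vanishes, then the geometric fundamental group of $Y$ fixes a non-zero vector in $\fg$. Indeed, on a compactification of $Y$, the degree zero graded piece of the adjoint bundle is the trivial bundle with fibre the Cartan algebra. A non-zero element of the Cartan algebra which is killed by all the simple roots other than $\alpha$ commutes with $\theta$. So the claim follows from (P3).

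Taking $Y=X$, we see that no $\theta_\alpha$ is identically zero, and lemma \ref{oper} applies. In its first alternative $\wedge^3\fg$ would have more horizontal sections than $G$-invariants, because the line $\wedge^3\mathfrak{sl}_2$ is fixed by the principal $\PGL_2$ and not by $G$. These sections are algebraic, as the connection is regular, and this contradicts (P2). The second alternative contradicts (P2) applied to the cover.

So on a cover there is a non-constant function on whose general fibres $\theta$ vanishes. By the claim, the geometric fundamental groups of the components of these fibres preserve a line in $\fg$. By lemma \ref{fibres}, $\fg$ comes from a curve.
\end{proof}

\end{document}
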